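# Expanders at all scales exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite connected graph of bounded degree in which all balls, over all centres and radii, are expanders with one common constant. This disproves a conjecture of Benjamini.

## 1. Introduction

Benjamini called an infinite connected graph of bounded degree an *expander at all scales* if all its balls are uniformly expanders. He conjectured in 2004 that no such graph exists; a version for Cayley graphs goes back to 1998. See [FvL, Conjecture 1.1]. We show that the conjecture is false.

**Theorem.** *There are an infinite connected graph $G$ of bounded degree and $\varepsilon>0$ with the following property. For every ball $U$ of $G$ and every $A\subset U$ with $|A|\le |U|/2$, at least $\varepsilon|A|$ edges join $A$ to $U\setminus A$.*

**Previous results.** To our knowledge the best earlier results are the following.

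- Graphs with property A satisfy the conjecture, by work of Brodzki, Niblo, Špakula, Willett and Wright [BNSWW]. They include the Cayley graphs of linear groups and of hyperbolic groups.
- Frączyk and van Limbeek [FvL] proved the analogue of the conjecture for all graphs of bounded degree, with balls replaced by heat kernels.
- The balls about *one fixed centre* can be expanders: put an expander on each level of a tree. See Benjamini and Kozma [BK] and [FvL, Example 1.5].

The new point is expansion about every centre. We do not settle the version for Cayley graphs, nor the version for sequences of finite graphs [BF].

**Method.** Our argument in Section 5 resembles the Markov-kernel approach to expansion of Li, Vigolo and Zhang [LVZ]. They isolate a domain of expansion in a measure space and work with a Markov kernel and an equivalent measure adapted to it. They return to ordinary expansion when the densities are bounded. We do this inside each ball. Our kernel is not reversible, so we prove the inequality we need directly.

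Like the warped cones in [LVZ], our graph is a stack of levels, indexed by time, with horizontal shortcuts. A forward step appends a letter from a huge alphabet, so a ball is dominated by the far future of its centre $x$. To mix the letters written since $x$, a vertex must know the time of $x$. Each vertex therefore records a guess for that time, and carries some erasable memory.

Erasing data already present in $x$ does not reduce the number of vertices in the future of $x$. Erasing later data does. We use this to arrange that improving the guess always leads to more vertices (Section 2). Section 3 defines the graph, Section 4 shows that the shortcuts do not spoil the count, and Section 5 builds the kernel.

The only external result we use is the theorem of Gabber and Galil [GG], [HLW, Theorem 8.2]. It gives $8$-regular multigraphs on $k^2$ vertices, for all $k$, with edge expansion bounded below by an absolute constant.

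Constants are fixed in the order $C,\tau,N,P,K,B,L,q,\Lambda$, each depending only on earlier ones. Intervals consist of integers, and $[i,j)$ is empty if $j\le i$.

## 2. Plans

### 2.1. Blocks, packets and cells

The *scale* $v(n)$ of a time $n\ge1$ is its $2$-adic valuation. The next time of the same scale is $n^+=n+2^{v(n)+1}$. Let $\lg k$ be the number of binary digits of $k$, with $\lg0=0$.

For an interval $I$ of times, let $V(I)$ be the set of scales occurring in $I$, and $V_2(I)$ the set of those occurring at least twice. Write $S\approx S'$ if $|S\triangle S'|=O(1)$. If $\lg|I|=\ell\geq1$, then $I$ contains every scale below $\ell-1$, every scale below $\ell-2$ at least twice, and one or two multiples of $2^{\ell-1}$. Hence

$$V(I)\approx V_2(I)\approx[0,\lg|I|),\qquad \lg|I|\le|V(I)|\le\lg|I|+1.\tag{1}$$

A *plan* of length $b\ge0$ is a partition of $(0,b]$ into intervals, called *blocks*, together with marks. A time is *first* if no earlier time of its block has the same scale. Every other time is a *packet*. The marks are as follows.

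- Each first time is *light* or *heavy*. Within a block, light times precede heavy times.
- Each packet is *doomed* or *undoomed*. For each block $(o,p]$ there must be an $e\ge p$ such that a packet $n$ of the block is doomed exactly when $n^+>e$.

The restriction $\kappa|_t$ of a plan to $(0,t]$ is a plan.

A packet $n$ *expires* at time $n^+$, and is *current* at the times in $[n,n^+)$. At most one packet of each scale is current at a given time. The *final* packets of a block $(o,p]$ are its packets that are current at time $p$. They satisfy $n>(o+p)/2$, and only they can be doomed. A block is determined by its endpoints, its number of light times, and its number of undoomed final packets.

A plan creates memory *cells*, named by birth time, kind and index:

- $\tau$ permanent cells at each time that does not begin a block;
- one permanent cell at each heavy time;
- two *pending* cells at each packet;
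- one *bonus* cell at each doomed packet;
- three *carried* cells at the earliest packet of each scale in each block.

The scale of a cell is that of its birth time. A current packet *holds* its pending and bonus cells, and the carried cells of its block and scale. When the packet $n$ expires, the following happens.

- If $n^+$ is in the same block, the pending cells become permanent and the carried cells pass to the packet $n^+$.
- Otherwise $n^+$ is a first time, and the carried and bonus cells die. If $n$ is doomed or $n^+$ is heavy, the pending cells die too, and we say that $n$ is *killed*. If not, they become permanent.

Let $\mathcal A(\kappa)$ be the set of cells alive at the end of $\kappa$. In every plan, a doomed packet loses all its cells when it expires.

A block is *proper* if all its final packets are doomed. It is *full* if it is proper and has no light times. For $\kappa$ of length $t<b$, let $\kappa^b$ be $\kappa$ followed by the full block $(t,b]$. In $\kappa^b$, every packet $n\le t$ that expires in $(t,b]$ loses all its cells.

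### 2.2. Counting cells

Let $\kappa$ have a proper last block $(p,b]$. Let $(o,p]$ be the preceding block; we also allow the choice $o=p$. Put
$$u=\lg(b-p),\qquad d=\lg(p-o).$$
Let $j$ and $h$ be the numbers of light times in $(p,b]$ and $(o,p]$ respectively. Let $m$ be the number of undoomed final packets of $(o,p]$.

The scales of the light times of a block are the scales of an initial segment of it. By (1), they are $\approx[0,j)$ and $\approx[0,h)$ for our two blocks. The undoomed final packets of $(o,p]$ have the scales $V_2((o,p])\cap V((p,e])\approx[0,m)$.

For $o\le p'\le p$, let $\kappa[p',j']$ be $\kappa|_{p'}$ followed by the proper block $(p',b]$ with $j'$ light times. Its parameters, computed with the same $o$, carry primes. Truncation preserves $e$, so

$$h'=\min(h,d')+O(1),\qquad m'=\min\big(d',\max(m,\lg(p-p'))\big)+O(1).\tag{2}$$

Given a time $t$, call a cell *old* if it is born by time $t$, and *new* otherwise. Let $H(\kappa)$ be the number of new cells in $\mathcal A(\kappa)$. For $t\le p$ put
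$$a=\max(o,t),\qquad w=\lg(p-a),\qquad g=\lg(a-o),\qquad Z=[h,d)\cup[\max(j,d),u).$$
Then $d=\max(w,g)+O(1)$. Let $Y$ be the set of scales of the undoomed packets in $(t,o]$ that are current at time $o$.

**Lemma 1.** *The following hold, with absolute implied constants.*

*(a) For a number $c$ depending only on $\tau,o,t,b$ and $\kappa|_a$,*

$$\begin{aligned}H(\kappa)={}&c-\tau\,\#\{\text{blocks}\}+3u-j-2\big|[g,d)\big|+\big|[\max(g,h),d)\big|\\&+3\big|[\max(g,u),d)\big|+\big|[\max(m,u),w)\big|-2\big|[\min(j,m),\min(u,w))\big|-2|Z\cap Y|+O(1).\end{aligned}\tag{3}$$

*(b) Up to $O(1)$ cells, the dead old cells consist of a set depending only on $o,t,b,\kappa|_a$, together with:*

- *the pending cells of the packets in $(o,a]$ that are current at time $a$ and have scale in $[\max(w,\min(j,m)),\min(d,u))$;*
- *the carried cells born in $(o,a]$ with scale in $[0,\min(g,u))$;*
- *the old pending cells of the packets that are current at time $o$ and have scale in $Z$.*

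*Proof.* Start with $\tau+2$ cells for each time after $t$. Subtract $\tau$ if it begins a block, and $2$ if it is a first time or a killed packet. Add $1$ if it is heavy, and add the living bonus and carried cells.

By (1), the last block contributes $-2u+(u-j)+u+3u+O(1)$.

In $(a,p]$ the first times have scales $\approx[g,d)$, and the heavy ones $\approx[\max(g,h),d)$.

The final packets of $(o,p]$ have scales $\approx[0,d)$. With $O(1)$ exceptions, the one of scale $i$ lies after $a$ iff $i<w$, and its carried cells were born after $a$ iff $i\ge g$. Likewise it has expired by time $b$ iff $i<u$, and it has been killed iff $\min(j,m)\le i<u$.

A packet current at time $o$ expires at the first time of its scale after $o$. The scales for which that time is heavy are $\approx Z$. Everything else about cells born by time $o$ is determined by $\kappa|_o$ and $b$. Both statements follow. ∎

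### 2.3. Moves

A *move* joins two plans $\kappa,\kappa'$ of the same length $b$. It can be used in either direction, and it has a *start* $s\le b$. There are four kinds.

**Ladder.** The plans differ only in the mark of one packet, the *toggled* packet, which is current at time $b$. Either it lies in the last block, and then $s=b$. Or it lies in the preceding block and the last block $(p,b]$ is proper, and then $s=p$.

**Cut.** The plan $\kappa'$ is $\kappa|_{b-1}$ followed by a block consisting of one light time, and $s=b-1$.

**Shift.** Here $\kappa'=\kappa[p',j']$ and $s=p'$. Each of $u,d,j,h,m$ changes by at most $C$. Either $p'=p$, or $p'=p-2^k$ with $|k-\min(j,m)|\le C$.

**Swap.** Here $p-o\ge2(b-p)$ and $|j-u|,|m-u|\le C$. We take $\kappa'=\kappa[p',j']$ with $s=p'=o+b-p$ and $j'=\min(\max(h,u),d)$.

Consider a swap and any $t\le p'$. Then $g\le u$, $w=d+O(1)$, $u'=d$ and $d'=u$. By (2), $m'=u+O(1)$ and $h'=\min(h,u)+O(1)$. Both plans have $Z\approx[h,d)$, and in both the other variable terms of (3) sum to
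$$2d-2u+2g+\big|[\max(g,h),d)\big|+O(1).$$
For both, the first two intervals in Lemma 1(b) are $\approx\emptyset$ and $\approx[0,g)$. Therefore

$$\text{a swap changes $H$, and the set of living old cells, by a bounded amount.}\tag{4}$$

The bound depends only on $|j-u|$ and $|m-u|$.

Call a set of scales *sparse* if its distinct elements differ by more than $N$.

**Proposition 2.** *There are absolute constants $C,\tau,N$ with the following property. Let $\kappa$ have length $b>t$. There is a sequence of $M=O(b-t)$ moves*
$$\kappa=\kappa_0,\ \kappa_1,\ \dots,\ \kappa_M=(\kappa|_t)^b,$$
*all with $s\ge t$ and all preserving $\kappa|_t$. If $M\ge N$, then for every sparse set $D$,*

$$H(\kappa_N)-H(\kappa_0)\ \ge\ 1+\#\{\text{old cells in }\mathcal A(\kappa_0)\setminus\mathcal A(\kappa_N)\text{ with scale in }D\}.\tag{5}$$

*Proof.* We build the sequence in phases. Call a phase *good* if, for every $k$, its first $k$ moves have two properties:

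- they raise $H+\tau\,\#\{\text{blocks}\}$ by at least $k/2-O(1)$;
- the scales of the old cells they lose lie in $O(1)$ intervals of length $k+O(1)$.

By Lemma 1(b), the second property holds when $u,d,j,h,m,w$ change by at most $k+O(1)$. This is so in every phase of shifts below. We apply (2) and (3) relative to the first plan of a phase, so errors do not accumulate. All implied constants in the phases are absolute, and we take $C$ large enough that all the steps are moves.

*Preparation.* If the last block is $(p,b]$ with $p<t$, apply a cut. Otherwise doom its undoomed final packets, latest expiry first. Each such ladder move adds one new cell. In both cases the phase is good, and the last block is now proper with $p\ge t$.

We continue in *rounds* of four phases. At the beginning of a round take $o=p$ if $p=t$, and otherwise let $(o,p]$ be the preceding block.

*Phase 1.* Let $m_0$ be the initial value of $m$. Let $k$ run from $\min(j,m)+1$ up to $\min(u,w)-3$, both computed at the outset. At step $k$ replace $j$ by $\max(j,k)$. If $k>m_0$, also replace $p$ by $p-2^k$.

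The total shift is at most $\frac12\min(b-p,p-a)$, so $u,w,d,h$ change by $O(1)$. After step $k$ we have $m=\max(m_0,k)+O(1)$ and $\min(j,m)=k+O(1)$. In (3), the term $-j$ falls by at most one per step, and the term containing $\min(j,m)$ rises by two per step. The other terms change by $O(1)$. So the phase is good. At its end,

$$\min(j,m)\ge\min(u,w)-O(1).\tag{6}$$

*Phase 2.* While $b-p<a-o$ and $2^{u+1}\le p-a$, replace $p$ by $p-2^u$ and $j$ by $u+1$.

Each step raises $u$ by one. Over the whole phase $p-a$ falls by a factor of at most three, so $w,d,h$ change by $O(1)$. If the phase is nonempty, then throughout it
$$u\le\min(g+1,w),\qquad j=u+O(1),\qquad m=\max(m_1,u)+O(1),$$
where $m_1$ is the initial value of $m$. So (6) persists. The term $3u-j$ rises by two per step, and $|[\max(m,u),w)|$ falls by at most one. The other terms change by $O(1)$. The phase is good.

*Phase 3.* This phase takes place only if $b-p\ge a-o$ and $p-o\ge2(b-p)$. Then $w\ge u$, so (6) gives $j=u+O(1)$ and $m\ge u-O(1)$. Every final packet of $(o,p]$ lies after $(o+p)/2\ge a$.

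Doom those undoomed final packets of $(o,p]$ that are current at time $b$, latest expiry first. Each ladder move adds one new cell, and afterwards $m=u+O(1)$. Now apply the swap, for which $p'\ge a$. The phase is good by (4).

At this point

$$\min(u,j,m)\ge w-O(1).\tag{7}$$

After a swap this follows from the parameters listed above (4). If there was no swap, then $p-a<2^{u+1}$ or $p-o<2(b-p)$, and (7) follows from (6).

*Phase 4.* If $o\le t$, first lower $j$ in unit steps until $j\le w$. Then, in either case, repeat the following while $p>a$. Replace $p$ by $p-2^{\max(w-2,0)}$. If $o\le t$, also replace $j$ by the minimum of $j$ and the new $w$.

In this loop $w$ falls by at most one per step, and by at least one in every two steps. Over the whole phase $u$ changes by $O(1)$. By (2), up to $O(1)$, each of $m$ and $h$ is the minimum of $d$ and its initial value. So (7) persists.

During the loop $\min(j,m)=w+O(1)$, as a shift requires. Indeed $j\le w$ if $o\le t$, and $m\le d=w$ if $o>t$.

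By (7), the first three terms on the second line of (3) are $O(1)$. Up to $O(1)$, the sum $-2|[g,d)|+|[\max(g,h),d)|$ rises by at least the fall in $d$. There are two cases.

- If $o>t$, then $d=w$, $j$ is constant, and $Z$ gains only $O(1)$ elements.
- If $o\le t$, then $Y=\emptyset$. The term $-j$ rises by one in each preliminary step, and then by the fall in $w$, up to $O(1)$.

So the phase is good. If $o\le t$, it ends with $p=t$ and $j=0$, and we are done. Otherwise one block has disappeared, and a new round begins.

Suppose the first $k$ moves include $i$ complete rounds with $o>t$. They meet $O(i+1)$ phases, and they lower the number of blocks by at least $i-1$. So, for an absolute integer $C_1$,
$$H(\kappa_k)-H(\kappa_0)\ge k/2-C_1(i+1)+\tau(i-1).$$
If $k\le N$, an interval of length $k+O(1)$ contains $O(1)$ elements of a sparse set, uniformly in $N$. Hence each phase loses $O(1)$ old cells with scale in $D$. After enlarging $C_1$, the inequality remains true for $k\le N$ with these cells subtracted from the left side.

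Take $\tau=C_1$ and $N=4C_1+2$. The right side is then $k/2-2C_1$, which gives (5). Since $0\le H\le(\tau+6)(b-t)$, it also gives $M=O(b-t)$. ∎

**Lemma 3.** *There is a constant $K_0$ such that each plan takes part in at most $K_0$ moves, and each move has a partial matching between $\mathcal A(\kappa)$ and $\mathcal A(\kappa')$ with these properties.*

- **(M1)** *A cell born by time $s$ is matched with itself if it is alive in both plans, and is unmatched otherwise.*
- **(M2)** *Permanent cells are matched with permanent cells, and held cells with held cells of the same scale.*
- **(M3)** *At most $K_0$ cells are unmatched. Each of the two plans has at most $K_0$ undoomed current packets later than $s$.*

*Proof.* For ladders and cuts this is immediate.

For a shift or a swap, $\kappa$ leaves boundedly many choices of $\kappa'$. Conversely, $\kappa$ is determined by $\kappa|_o,p,j,h,m$, and $\kappa'$ leaves boundedly many choices of $o,p,j,h,m$. For a swap, note that $h$ is within $O(1)$ of $h'$ or of $j'$.

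Lemma 1(a) and (4), with $t=0$, show that the numbers of living cells differ by a bounded amount. Lemma 1(b) and (4), with $t=s$, show that the living cells born by time $s$ agree with boundedly many exceptions. For a shift, use here that $w\le\min(j,m)+C+1$ and $w'=0$.

With $O(1)$ exceptions, the current packet of scale $i<\max(u,d)$ exists, and it is undoomed exactly when $i\in[u,m)$. The larger scales are determined by $\kappa|_o$. So at all but boundedly many scales, both plans have no current packet, or both have one with the same mark.

Undoomed current packets later than $s$ occur only in $\kappa$. Taking $t=s$, their scales are $\approx[u,\min(m,w))$. This interval has bounded length, because $w\le j+C+1\le u+C+2$ for a shift and $m\le u+C$ for a swap.

Match the cells born by time $s$ as (M1) requires. Then match as many of the remaining held cells as possible, scale by scale. Finally match as many of the remaining permanent cells as possible. By the counts above, boundedly many cells are left. ∎

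Fix one such matching for each move.

## 3. The graph

Let $L$ be even and let $\Lambda$ be a multiple of $2q^{\tau+6}$. A *tape* of length $b$ is an $L\times b$ array over $\{0,\dots,\Lambda-1\}$. Its rows are *tracks*, and its columns are indexed by times. A *frame* is a plan and a tape of the same length. A *state* $z$ is a frame together with a value $z(c)\in\mathbb Z/q$ for each living cell $c$. The *time* of a state is its length.

We join states by undirected edges of integer length.

**Vertical edges.** Join a state of time $n-1$ to a state of time $n$ if the second frame extends the first and the cells alive in both have equal values. Exceptions, called *rewrites*, are allowed for cells held by the packet expiring at time $n$. The length of the edge is $4LB$ plus the number of rewrites. It is traversed *forward* or *backward* according to the direction of time.

Suppose that the frame of $z$, of time $b$, extends that of $y$, of time $t$. A forward path from $y$ to $z$ exists exactly when every common cell $c$ with $y(c)\ne z(c)$ is held in $y$ by a packet expiring by time $b$. The shortest such path has length

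$$4LB(b-t)+\#\{c\text{ alive in both}:y(c)\ne z(c)\}.\tag{8}$$

**Links.** A *link* joins two frames of the same length $b$. It has a start $s$, a partial matching of living cells, and an *offset* in $\mathbb Z/q$ for each matched pair. Reversing the link negates the offsets. Offsets are zero unless stated otherwise.

Every move gives a *primitive* link, with any tape, which is left unchanged. If the last block $(p,b]$ is full, there are four more types of primitive link. They preserve the plan, have $s=p$, and match every cell with itself.

- *Rotation.* On one track, within $(p,b]$, delete the first symbol and append any symbol.
- *Flip.* Change the symbol of track 1 at time $p+1$ by $2i\leftrightarrow2i+1$. The parity of this symbol is called the *flag*.
- *Mixing.* Change the tape on $(p,b]$ along an edge of a fixed Gabber–Galil graph on the set of such tape segments. The size of this set is a square.
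- *Shear.* Keep the tape. The $i$-th living cell born at time $n>p$ gets as offset the $i$-th lowest base-$q$ digit of the symbol of track 1 at time $n$.

*Frozen* links are defined recursively. Take any link between frames of length $p<b$. Extend both frames by the full block $(p,b]$ and by the same tape segment. Its flag must be $0$ if the given link is primitive and $1$ if it is frozen. Keep the start $s$, and keep the matched pairs that are still alive, with their offsets. Match each living cell born after $p$ with itself. By (M2), the two cells of a pair survive or die together.

By induction, every link satisfies (M1)–(M3) with the same $K_0$, and also the following.

- **(M4)** Cells born by time $s$ have offset zero. The two frames agree up to time $s$, except possibly for the mark of one *toggled* packet. That packet is current at time $s$ and lies in the block containing $s$.

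Because of the flag, the frozen links at a frame correspond either to the primitive links or to the frozen links at one shorter frame. So their number is at most the largest number of primitive links at a frame.

**Horizontal edges.** Put $P=2^{N+4}$. The *reach* of a link is $b-P(b-s)$, which is at most $s$. A current packet, at either end of the link, is *exposed* if it is toggled, or if it is undoomed and later than the reach. Discard every matched pair that contains a cell held by an exposed packet. The cells that are now unmatched, at either end, are *loose*.

By (1), at most $\log_2P+1$ current packets lie after the reach and not after $s$. With (M3), this bounds the number of loose cells, counted at both ends, by a constant $K$. Put $B=2(K+6)$.

Join two states if their frames are linked and the values in each retained pair differ by its offset. Loose cells take arbitrary values. The length is $5B$ if the link is a ladder move and $6B$ otherwise, including for all frozen links. To this we add a *surcharge* of $1$ for each loose cell with nonzero value, at each end.

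There is a constant $K_1$, independent of $\Lambda$, such that every state has

$$\le K_1\text{ backward edges},\qquad\le K_1\text{ move or flip edges},\qquad\le K_1\Lambda\text{ horizontal edges}.\tag{9}$$

The number of forward edges at a state and the lengths of edges are also bounded. Every state is connected to the unique state of time $0$.

Let $G$ be obtained by deleting loops and replacing each edge by a path of its length. It is infinite, connected and of bounded degree. Let $\rho$ be its metric.

## 4. Shortest paths

Say that a path of states is *confined to $[n,T]$* if all its times lie in $[n,T]$ and all its horizontal edges have reach at least $n$. Call an edge of such a path an *early toggle* if it toggles a packet $\le n$. Call a packet $\le n$ *long* if it expires after $T$. By (M1) and (M4), along such a path:

- the tape up to time $n$ is constant, as are the values of the cells that are permanent at time $n$;
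- the plan restricted to $(0,n]$ changes only at early toggles, each time by a ladder move in its last block;
- the cells of a long packet change value only at edges that toggle it.

**Lemma 4.** *Let a path confined to $[n,T]$ lead from a state $y$ of time $n$ to a state $z$ of time $T$. Then some path from $y$ to $z$ of no greater length consists of ladder edges at time $n$, followed by forward edges.*

*Proof.* Repeat the early toggles, in order, as ladder edges at time $n$ with $s=n$. At each of these only the cells of the toggled packet are loose. Give them the value $0$, with one exception: at the last toggle of a packet, those of its cells that are alive in $z$ get their values in $z$.

Then go forward to $z$. This is possible because a long packet that is never toggled has the same values in $y$ and $z$.

The new path has length
$$4LB(T-n)+5B\,\#\{\text{early toggles}\}+\sum_c e(c).$$
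Here $c$ runs over the cells held at time $n$ under either mark, at most six of each scale. If the packet of $c$ is toggled, $e(c)$ is the number of the two states $y,z$ in which $c$ is alive and nonzero. Otherwise $e(c)=1$ if $c$ is alive in $z$ with $z(c)\ne y(c)$, and $e(c)=0$ if not.

Call an edge of the original path *wasteful* unless it is a forward edge, or a ladder edge that is an early toggle. The original length is at least the first two terms above, plus $B$ for each wasteful edge, plus all surcharges and rewrites.

A wasteful edge *disturbs* $c$ in three cases: $c$ is loose at it; it toggles a packet of the scale of $c$; or it goes backward from a time of that scale. It disturbs at most $K+6$ of our cells. Since $e(c)\le2$, its spare length $B$ pays for them.

It remains to pay for an undisturbed cell $c$ with surcharges and rewrites of $c$ itself.

Suppose its packet is never toggled. Then $c$ cannot come back to life after dying. If $e(c)=1$, it is alive throughout, and its value changes at a rewrite or at an edge where it is loose. Either costs at least $1$.

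Suppose its packet is toggled. All these toggles are ladder edges, and no backward edge crosses the packet's expiry time. So the packet stays current until its last toggle. If $y(c)\ne0$, there is a surcharge on entering the first edge where $c$ is loose. If $z(c)\ne0$, there is a surcharge on leaving the last such edge, or there is a later rewrite. These two charges are distinct. ∎

**Lemma 5.** *The following holds if $L$ is large enough. Let a path confined to $[n,T]$ join two states $z,z'$ of time $T$. Let its lowest time be $T-\ell$, where $\ell\ge2^{-N-1}(T-n)>0$. Then it is not a shortest path.*

*Proof.* Let $\Sigma$ be the total length of its edges that toggle long packets. Its length is at least $8LB\ell+\Sigma$. We construct a shorter horizontal path. Implied constants are independent of $L,q,\Lambda$.

To *fold* a state of time $T$ over $t<T$, follow the moves of Proposition 2 by horizontal edges, keeping the values of matched cells. This has length $O(T-t)$, and it ends with the full last block $(t,T]$.

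*Step 1: the tape.* A horizontal edge of the given path at time $b$ has $b-s\le(T-n)/P\le\ell/8$. So the tapes of $z$ and $z'$ agree up to time $t=\max(n,T-\lfloor9\ell/8\rfloor)$.

Fold $z$ over $t$, write the tape of $z'$ using $L(T-t)$ rotations, and undo the folding. All these rotations have the same loose cells. Set them to zero at the first rotation and restore them at the last. The total length is at most $7LB\ell+O(T-n)$. We have now given $z$ the tape of $z'$ and changed nothing else.

*Step 2: the early toggles.* Fold this state and $z'$ over $n$. It remains to connect the two folded states. All remaining edges will have $s=n$, and hence a common reach. Call a long packet *recent* if it is later than this reach. Using one or two flips, make the flag $0$ and set the cells of the undoomed recent packets to zero.

Along the given path, the plan restricted to $(0,n]$ is determined by the number of undoomed final packets in its last block. This number changes by $\pm1$ at each early toggle. The final packets that are not long expire first, so they account for the lowest steps of this walk. There are at most $T-n$ of them.

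Replace each maximal run of such low steps by a monotone run with the same endpoints. Every run except possibly the first and the last disappears. At most $2(T-n)$ low steps remain.

Perform the resulting toggles in order. For a low step use the frozen ladder link. For a long packet use the ladder move in the block preceding $(n,T]$, and give its cells the values they received in the given path. As an exception, keep recent packets at zero whenever they are undoomed. Each toggle of a long packet is then no longer than the original edge. So this step has length at most $\Sigma+O(T-n)$.

*Step 3: the remaining values.* The plan is now correct. So are all cells born by time $n$, except those of undoomed recent packets. Use rotations to write on track 1 the offsets needed for the cells born after $n$. Apply the shear, and restore track 1. At the last edge give the undoomed recent packets their required values. This has length $O(T-n)$.

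The whole path has length at most $7LB\ell+\Sigma+C_2(T-n)$ for a constant $C_2$. Any even $L>2^{N+1}C_2$ will do. ∎

Fix such an $L$. For states $x$ and $z$, choose a shortest path from $x$ to $z$ whose final run of forward edges is as long as possible. Let $y$ be the state where this run begins. Let $t$ and $b$ be the times of $y$ and $z$.

**Proposition 6.** *Suppose $t<b$.*

*(a) If $y\ne x$, the edge preceding $y$ is horizontal.*

*(b) There is a sparse set $D$ with the following property. Let $c$ be held in $y$ by an undoomed packet that expires by time $b$ and has scale outside $D$. Then one of the following holds:*

- *$y(c)=0$;*
- *$c$ is alive in $x$ and $y(c)=x(c)$;*
- *setting $c$ to zero in $y$ gives a state strictly closer to $x$.*

*Proof.* (a) By Lemma 5 with $[n,T]=[t,t+1]$, a backward edge followed by a forward edge is never a shortest path.

(b) Let $n$ be an undoomed packet of $y$ with $n\le t<n^+\le b$. Follow the path back from $y$ for as long as the time stays in $[n,n^+)$ and no edge exposes $n$. On this stretch every horizontal edge has reach at least $n$. The packet stays undoomed, and its cells keep their values and are never loose. The stretch ends in one of four ways.

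1. It reaches $x$. Then the cells of the packet have their values in $x$.
2. It meets a horizontal edge that exposes $n$. If a cell $c$ of the packet is nonzero, set it to zero from that edge until $y$. This is still a path, and it saves a surcharge.
3. It meets a forward edge from time $n-1$ to time $n$. The path from this edge to $z$ is confined to $[n-1,b]$. Lemma 4 gives a shortest path with a longer final forward run, which is impossible.
4. It meets a backward edge from time $n^+$. Consider the path from this edge until the final run returns to time $n^+$. It is confined to $[n,n^+]$ and visits time $t$. By Lemma 5, $n^+-t<2^{v(n)-N}$.

Let $D$ be the set of scales for which case 4 occurs, and let $i<i'$ be two of them. The two expiry times are distinct multiples of $2^i$, and both lie in $(t,t+2^{i'-N})$. Hence $i'-i>N$. ∎

## 5. Expansion of balls

For a state $y$ with plan $\kappa$ and time $t<b$, define $\mathcal C(y,b)$ as the set of states with plan $\kappa^b$ whose tape extends that of $y$ and whose cells born by time $t$ have their values in $y$. These states are at distance $4LB(b-t)$ from $y$.

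Fix a state $x$ of time $t_0$ and an integer $r\ge4LB$. Let $\mathcal B$ be the set of states within distance $r$ of $x$. Our domain of expansion is
$$\mathcal C=\mathcal C(x,b_0)\subset\mathcal B,\qquad b_0=t_0+\lfloor r/(4LB)\rfloor.$$
Our measure on $\mathcal B$ is
$$\omega(z)=\mu^{\min(r-\rho(x,z),\,9LB)},\qquad\mu=\Lambda^{2/(9B)}.$$
Its density is bounded above and below, uniformly in $x$ and $r$.

**Proposition 7.** *For suitable $q$ and $\Lambda$ there is a constant $R$, independent of $x$ and $r$, with the following property. There are a set $\mathcal X\subset\mathcal B$ within distance $R$ of $\mathcal C$, and a Markov kernel $\Pi$ from $\mathcal B\setminus\mathcal X$ to $\mathcal B$ with steps of length at most $R$, such that*

$$\sum_z\omega(z)\Pi(z,z')\le\tfrac12\,\omega(z')\qquad\text{for all }z'\in\mathcal B.\tag{10}$$

*Proof.* We define $\Pi(z,\cdot)$ by the first of five rules that applies. The *load* of a rule is the maximum over $z'$ of its contribution to $\sum_z\omega(z)\Pi(z,z')/\omega(z')$. We count predecessors using (9).

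**Rule 1.** If $\rho(x,z)\le r-4LB$, choose one forward neighbour without rewrites for each of the $\Lambda^L$ possible new tape columns. Move to one of them uniformly. The load is at most $K_1\mu^{4LB}\Lambda^{-L}=K_1\Lambda^{-L/9}$.

From now on $\rho(x,z)>r-4LB$, so $z\ne x$. Getting closer to $x$ by at least $k$, where $0\le k\le5B$, multiplies $\omega$ by at least $\mu^k$. Take the path and $y,t,b$ as defined before Proposition 6.

**Rule 2.** If $t=b$, move to the preceding state of the path. The last edge is backward or horizontal, so the load is at most $K_1\mu^{-1}+K_1\Lambda\mu^{-5B}$. Note that $\Lambda\mu^{-5B}=\Lambda^{-1/9}$.

Now let $t<b$. Apply Proposition 2 to $t$ and the plan of $z$, and put $k=\min(M,N)$. Let $\psi$ be the composite of the matchings of the first $k$ moves. These moves have $s\ge t$, so $\psi$ matches old cells with themselves and new cells with new cells.

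A *target* is a state with plan $\kappa_k$, the tape of $z$, and values as follows.

- An old cell has its value in $z$ if it is alive there, and its value in $y$ otherwise.
- A new cell of the form $\psi(c)$ has the value $z(c)$.
- The other new cells, $\beta$ in number, have arbitrary values.

There are $q^\beta$ targets. Each is joined to $z$ by $k$ move edges: in the intermediate plans use the same rule for old cells, and keep new values constant along chains of matched cells. By (8), no target is farther from $x$ than $z$ is.

**Rule 3.** If some target is strictly closer to $x$ than $z$, move to it. The load is at most $(N+1)K_1^N\mu^{-1}$.

**Rule 4.** If $M\ge N$, move to a uniformly chosen target.

To bound the load, take $D$ from Proposition 6. Call a cell of $z$ that is unmatched by $\psi$ *free* if it is new, or if it is old, dead in $\kappa_N$, and has scale in $D$. Let $\nu$ be the number of free cells. The difference $H(\kappa_N)-H(\kappa_0)$ equals $\beta$ minus the number of unmatched new cells of $z$. So (5) gives $\beta\ge\nu+1$.

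Let $z'$ be a target, and let $c$ be an unmatched cell of $z$ that is not free. If $c$ is alive in $\kappa_N$, then $z(c)=z'(c)$.

Otherwise $c$ survives in one extension of the plan of $y$ to time $b$ and dies in another. So it is held in $y$ by an undoomed packet that expires by time $b$. We have $z(c)=y(c)$, since otherwise (8) would make the targets closer to $x$ than $z$. The third alternative of Proposition 6(b) would have the same effect, because $c$ is dead in the targets. As Rule 3 does not apply, $z(c)$ is $0$ or $x(c)$.

Now fix $z'$ and count the states $z$ sent to it. There are at most $K_0^N$ choices for the sequence of moves. Each leaves at most $NK_0$ cells of $z$ unmatched. For each such cell $c$, specify whether it is free, or has the value $0$, $x(c)$ or $z'(c)$.

A specification with $\nu$ free cells allows at most $q^\nu$ states $z$. Each of them has $\Pi(z,z')\le q^{-\nu-1}$ and $\omega(z)\le\omega(z')$. So the load is at most $K_0^N4^{NK_0}/q$. Fix $q$ so that this is at most $1/4$.

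In the remaining case $M<N$. Choose a target $\hat z$. Its old cells are permanent in $y$ or are held by packets that have not expired, so $\hat z\in\mathcal C(y,b)$.

**Rule 5.** If $y\ne x$, let $y'$ precede $y$ on the path. The edge from $y'$ to $y$ is horizontal by Proposition 6(a). Flip the flag of $\hat z$ if necessary, keeping all values, so that the link of this edge can be frozen. Let $z'\in\mathcal C(y',b)$ have the same tape on $(t,b]$ and the same new values as $\hat z$. Move from $z$ to $z'$.

The frozen link gives an edge between $\hat z$ and $z'$. Indeed, freezing lowers the reach. So a packet exposed in the original link either is still exposed, or has expired and lost all its cells. Thus every pair of old cells retained in the frozen link was retained in the original one.

Also $\rho(x,z')\le\rho(x,y')+4LB(b-t)\le\rho(x,z)-5B$. So the load is at most $(N+1)K_1^{N+1}\Lambda\mu^{-5B}$.

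Let $\mathcal X$ be the set of states to which no rule applies. For these, $y=x$ and $\rho(x,z)=\rho(x,\hat z)=4LB(b-t_0)$. Hence $b=b_0$ and $\hat z\in\mathcal C$, at bounded distance from $z$.

The loads of Rules 1, 2, 3 and 5 tend to zero as $\Lambda\to\infty$. Fix $\Lambda$ so that their sum is at most $1/4$. ∎

*Proof of the Theorem.* Enlarge $R$ so that it exceeds every edge length. Below, $\lesssim$ hides constants independent of the ball and of $f$. For $f:\mathcal B\to\mathbb R$ put
$$\mathcal E(f)=\sum_{z,z'\in\mathcal B,\ \rho(z,z')\le R}|f(z)-f(z')|,$$
and let $\bar f$ be the mean of $f$ on $\mathcal C$.

*The set $\mathcal C$.* Write $\mathcal C=\Theta\times\Gamma$. Here $\Theta$ is the set of tape segments on $(t_0,b_0]$, and $\Gamma$ is the group of values of the living cells born after $t_0$. Mixing and shear edges that keep the values of loose cells stay inside $\mathcal C$.

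Let $F(\gamma)$ be the mean of $f(\cdot,\gamma)$. Expansion of the mixing graph, applied to the level sets of $f$, gives
$$\sum_{\theta,\gamma}|f(\theta,\gamma)-F(\gamma)|\lesssim\mathcal E(f).$$
As in the zig-zag product [RVW], the mixed coordinate now randomises the other one. The shear is $(\theta,\gamma)\mapsto(\theta,\gamma+\sigma(\theta))$, where $\sigma(\theta)$ is uniform in $\Gamma$ when $\theta$ is uniform in $\Theta$. Using the last inequality twice, together with the shear edges, we get
$$\sum_{\theta,\gamma}|F(\gamma)-\bar f|\le\sum_{\theta,\gamma}|F(\gamma)-F(\gamma+\sigma(\theta))|\lesssim\mathcal E(f).$$
So $\sum_{\mathcal C}|f-\bar f|\lesssim\mathcal E(f)$. Since $\mathcal X$ lies within distance $R$ of $\mathcal C$ and degrees are bounded, also $\sum_{\mathcal X}|f-\bar f|\lesssim\mathcal E(f)$.

*The set $\mathcal B$.* By (10),
$$\begin{aligned}\sum_{z\in\mathcal B\setminus\mathcal X}\omega(z)|f(z)-\bar f|&\le\sum_{z,z'}\omega(z)\Pi(z,z')\big(|f(z')-\bar f|+|f(z)-f(z')|\big)\\&\le\tfrac12\sum_{z'\in\mathcal B}\omega(z')|f(z')-\bar f|+\mu^{9LB}\mathcal E(f).\end{aligned}$$
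Add the sum over $\mathcal X$ and absorb the first term on the right. Since $1\le\omega\le\mu^{9LB}$, we obtain

$$\sum_{\mathcal B}|f-\bar f|\lesssim\mathcal E(f).\tag{11}$$

*Balls of $G$.* Let $U$ be the ball of integer radius $r'$ about a vertex $\xi$ of $G$. If $r'<2R+4LB$, then $U$ is connected and of bounded size, and the claim is trivial. Otherwise choose a state $x$ within distance $R$ of $\xi$, and put $r=r'-2R$.

Every path of length at most $R$ that starts in $\mathcal B$ stays in $U$. Also, every vertex of $U$ is joined to $\mathcal B$ inside $U$ by a path of length at most $5R$. If the vertex is within $4R$ of $\xi$, go to $\xi$ and then to $x$. Otherwise follow a shortest path towards $\xi$ for $3R$ steps, and continue to the next state.

Since degrees are bounded, each edge lies on boundedly many paths of length at most $5R$. So (11) gives, for every $f:U\to\mathbb R$,
$$\sum_U|f-\bar f|\lesssim\sum_{\text{edges }\eta\eta'\text{ of }U}|f(\eta)-f(\eta')|.$$
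Take $f=1_A$ with $|A|\le|U|/2$. The left side is at least $|A|$, and the right side is the number of edges between $A$ and $U\setminus A$. ∎

## References

[BF] I. Benjamini and M. Frączyk, *A note on the structure of expanders*, arXiv:2010.08944.

[BK] I. Benjamini and G. Kozma, *Nonamenable Liouville graphs*, arXiv:1010.3365.

[BNSWW] J. Brodzki, G. Niblo, J. Špakula, R. Willett and N. Wright, *Uniform local amenability*, J. Noncommut. Geom. 7 (2013).

[FvL] M. Frączyk and W. van Limbeek, *Heat kernels are not uniform expanders*, Ann. H. Lebesgue 7 (2024), 1301–1321. Numbering as in arXiv:1905.13584.

[GG] O. Gabber and Z. Galil, *Explicit constructions of linear-sized superconcentrators*, J. Comput. System Sci. 22 (1981).

[HLW] S. Hoory, N. Linial and A. Wigderson, *Expander graphs and their applications*, Bull. Amer. Math. Soc. 43 (2006), 439–561.

[LVZ] K. Li, F. Vigolo and J. Zhang, *A Markovian and Roe-algebraic approach to asymptotic expansion in measure*, arXiv, August 2020.

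[RVW] O. Reingold, S. Vadhan and A. Wigderson, *Entropy waves, the zig-zag graph product, and new constant-degree expanders*, Ann. of Math. 155 (2002).
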